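\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\be}{\beta}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
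\newcommand{\muu}{\vec{\mu}}
\newcommand{\rhoo}{\vec{\rho}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Hyperbolic sinh-Gordon model in the full subcritical regime]
{Gibbs dynamics for the hyperbolic sinh-Gordon and Liouville models in the full subcritical regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct global stationary solutions of the stochastic damped sinh-Gordon and Liouville wave equations on the two-dimensional torus for every $0<\be^2<8\pi$. This range is optimal: for $\be^2\ge 8\pi$ the renormalized truncated dynamics converge to the linear dynamics. The solutions preserve the Gibbs measure, are exponentially mixing, and have the form $u=\Psi+v$, where $v$ solves the usual remainder equation driven by the multiplicative chaos of the stochastic convolution $\Psi$. For $\be^2>(16-8\sqrt3)\pi$ the remainder is unbounded on every open set, and its singular set has Hausdorff dimension exactly $2-\frac{4\pi}{\be^2}-\frac{\be^2}{16\pi}$. The main tool is that the Gibbs measure describes the solution on spacelike surfaces, and not only at fixed times. The solutions are weak in the probabilistic sense, and we do not prove uniqueness in the presence of singular points.
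\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The sinh-Gordon and Liouville models}

Let $\T^2=(\R/2\pi\Z)^2$, $\be>0$, $\iota_+>0$ and $\iota_-\ge0$. We study the equation
\begin{equation}\label{eq}
\dt^2u+\dt u+(1-\Delta)u+\be\big(\iota_+e^{\be u}-\iota_-e^{-\be u}\big)=\sqrt2\,\xi,
\qquad (t,x)\in\R_+\times\T^2,
\end{equation}
where $\xi$ is space-time white noise. For $\iota_+=\iota_-$ this is the defocusing hyperbolic sinh-Gordon model, and for $\iota_-=0$ it is the hyperbolic Liouville model. It is the canonical stochastic quantization \cite{RSS} of the field theory with exponential interaction \cite{AH}. The purpose of such an equation is to produce the Euclidean measure as its long-time equilibrium. With Wick renormalization, that measure is non-trivial exactly when $\be^2<8\pi$, the subcritical range of Gaussian multiplicative chaos (GMC).

In the parabolic setting, after work of Garban \cite{Garban} and Oh, Robert, and Wang \cite{ORW}, the Liouville dynamics was constructed in the whole range $\be^2<8\pi$ by Hoshino, Kawabi, and Kusuoka \cite{HKK}. Their argument uses parabolic smoothing and a comparison principle. Neither is available for \eqref{eq}, and the known ranges are much smaller. The hyperbolic Liouville model was solved in \cite{ORW} for $\be^2<\frac{32-16\sqrt3}{5}\pi\approx0.86\pi$. Forlano and Zine \cite{FZ} then developed an $L^\infty$-theory based on the explicit wave kernel. They obtained local well-posedness of both models for $\be^2<\frac{6\pi}5$. They also obtained invariant Gibbs dynamics, for $\be^2<\frac{6\pi}5$ in the Liouville case and for $\be^2<\frac{2\pi}{11}$ in the sinh-Gordon case.

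There is a reason to doubt that \eqref{eq} makes sense up to $8\pi$. For the sine-Gordon interaction, the parabolic equation can be solved for all $\be^2<8\pi$ \cite{HS,CHS}, but Zine \cite{Zine} found that the hyperbolic equation becomes critical at $\be^2=6\pi$. At that value the variance of the space-time chaos blows up. The same divergence occurs for the real chaos in \eqref{eq}.

We show that the exponential models nevertheless have Gibbs dynamics up to $8\pi$, and we describe the singularities which appear on the way.

\subsection{Setup and main results}

Let $\mu_1$ be the Gaussian free field on $\T^2$ with covariance $(1-\Delta)^{-1}$, let $\mu_0$ be white noise, and set $\muu_1=\mu_1\otimes\mu_0$ and $\cH^s=H^s(\T^2)\times H^{s-1}(\T^2)$. Fix an even non-negative $\eta\in C_c^\infty(B(0,1))$ of integral one. We write $\eta_\dl=\dl^{-2}\eta(\cdot/\dl)$ and $f_\dl=\eta_\dl*f$, the convolution being in space only. Limits $\dl\to0$ are taken along $\dl=2^{-m}$.

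For $\be^2<8\pi$ the measures
\[
M^\pm_\dl[f]=\exp\Big(\pm\be f_\dl(x)-\tfrac{\be^2}2\E_{\mu_1}[f_\dl(0)^2]\Big)dx
\]
converge in $\mu_1$-probability to the chaos measures $M^\pm[f]$; see Lemma \ref{LEM:gmc}. We put
\[
M=\iota_+M^++\iota_-M^-,\qquad U(f)=M[f](\T^2),\qquad d\rho=Z^{-1}e^{-U}d\mu_1 .
\]
The Gibbs measure is $\rhoo=\rho\otimes\mu_0$. It is equivalent to $\muu_1$ and has a bounded density.

If $u(t)$ has law $\rho$ for every $t\ge0$, the renormalized nonlinearity of $u$ is well defined. We use the following measures on $\R_+\times\T^2$:
\[
\cM^\pm=dt\,M^\pm[u(t)],\qquad \cM=\iota_+\cM^++\iota_-\cM^-,\qquad
\cN=\be(\iota_+\cM^+-\iota_-\cM^-).
\]

\begin{definition}\label{DEF:sol}
A \emph{Gibbs solution} of \eqref{eq} consists of a filtered probability space, a space-time white noise $\xi$ for this filtration, and an adapted process $(u,\dt u)\in\bigcap_{\eps>0}C(\R_+;\cH^{-\eps})$ which has law $\rhoo$ at each time and satisfies
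\begin{equation}\label{eq2}
\dt^2u+\dt u+(1-\Delta)u+\cN=\sqrt2\,\xi .
\end{equation}
We call it \emph{causal} if
\begin{equation}\label{causal}
\E\,\Phi\Big(\frac1h\int\ind_{\{\phi(x)<t<\phi(x)+h\}}\,g(x)\,d\cM(t,x)\Big)\le\E_\rho\,\Phi\Big(\int_{\T^2}g\,dM\Big)
\end{equation}
for every $1$-Lipschitz $\phi:\T^2\to\R$, every $h>0$, every continuous $g\ge0$, and every convex non-decreasing $\Phi:\R_+\to\R_+$.
\end{definition}

For constant $\phi$, the bound \eqref{causal} is just Jensen's inequality. Causality says that it persists on tilted surfaces, including light cones.

Given a Gibbs solution, let $\Psi$ be the solution of the linear equation ($\iota_\pm=0$) with the same data and noise, and let $\Theta^\pm=dt\,M^\pm[\Psi(t)]$. These are the stochastic objects of \cite{ORW,FZ}. In those works one solves, for $v=u-\Psi$, the remainder equation
\begin{equation}\label{veq}
\dt^2v+\dt v+(1-\Delta)v=-\be\big(\iota_+e^{\be v}\Theta^+-\iota_-e^{-\be v}\Theta^-\big),\qquad (v,\dt v)|_{t=0}=0 .
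\end{equation}
The measures $\Theta^\pm$ are singular, so we must specify a representative of $v$. We set $v(z)=\lim_{\dl\to0}v_\dl(z)$ wherever this limit exists and is finite. The set $\cS\subset\R_+\times\T^2$ where it does not is the \emph{singular set}.

\begin{theorem}\label{THM:1}
Let $0<\be^2<8\pi$. Then \eqref{eq} has a stationary causal Gibbs solution with the following properties.

\smallskip\noindent
\textup{(i)} Almost surely, $v=u-\Psi$ belongs to $C(\R_+;H^s(\T^2))$ for some $s=s(\be)>0$, the set $\cS$ is null for $\Theta^\pm$, and
\[
\cM^\pm=e^{\pm\be v}\,\Theta^\pm .
\]
In particular, $v$ is a global solution of \eqref{veq}.

\smallskip\noindent
\textup{(ii)} Let $O_1,\dots,O_m\subset\T^2$ be open, and let $t_1,\dots,t_m\ge0$ satisfy $|t_j-t_k|<\dist(O_j,O_k)$ for $j\ne k$. Then $(u(t_j)|_{O_j})_{j\le m}$ has the law of $(f|_{O_j})_{j\le m}$ under $\rho$.

\smallskip\noindent
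\textup{(iii)} There are absolute constants $C,c>0$ such that, for all $t_0,t\ge0$,
\begin{equation}\label{mix}
|\Cov(F,G)|\le Ce^{-ct}\|F\|_{L^2}\|G\|_{L^2}
\end{equation}
whenever $F$ is a function of $(u,\dt u)|_{[0,t_0]}$ and $G$ is a function of $(u,\dt u)|_{[t_0+t,\infty)}$.
\end{theorem}

Weighting the probability measure by $\frac{d\muu_1}{d\rhoo}$, evaluated at the initial data, gives a global solution of \eqref{veq} for Gaussian free field data. By \eqref{mix}, its law at time $t$ converges to $\rhoo$ in total variation, and the time averages of any $\rhoo$-integrable observable converge almost surely to its Gibbs expectation. In this sense canonical stochastic quantization works in the whole subcritical range.

Our second result measures the singular set. Let
\begin{equation}\label{dbeta}
d_\be=2-\frac{4\pi}{\be^2}-\frac{\be^2}{16\pi}.
\end{equation}
This number increases with $\be^2\in(0,8\pi)$. It vanishes at $\be^2=(16-8\sqrt3)\pi\approx2.14\pi$, equals $\frac34$ at $\be^2=4\pi$, and tends to $1$ as $\be^2\to8\pi$.

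\begin{theorem}\label{THM:2}
Let $(16-8\sqrt3)\pi<\be^2<8\pi$. For every causal Gibbs solution, the following statements hold almost surely.

\smallskip\noindent
\textup{(i)} For every non-empty open set $O\subset\R_+\times\T^2$, the set $\cS\cap O$ has Hausdorff dimension $d_\be$, and $v\notin L^\infty(O)$.

\smallskip\noindent
\textup{(ii)} The function $v(t,\cdot)$ is continuous for all $t$ outside a set of Hausdorff dimension at most $d_\be<1$.
\end{theorem}

Thus, in most of the subcritical range, these solutions lie outside every $L^\infty$-based framework.

Finally, we consider the truncated dynamics of \cite{FZ}. Let $\Pi_N$ be the multiplier with symbol $\chi(n/N)$, where $\chi\in C_c^\infty(\R^2)$ is even and equals $1$ near the origin. Let $\gamma_N=\exp(-\frac{\be^2}2\E_{\mu_1}[(\Pi_Nf)(0)^2])$ and
\begin{equation}\label{UF}
U_N(f)=\gamma_N\int_{\T^2}\big(\iota_+e^{\be\Pi_Nf}+\iota_-e^{-\be\Pi_Nf}\big)dx .
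\end{equation}
With $\nabla$ denoting the $L^2$-gradient, the equation
\begin{equation}\label{eqN}
\dt^2u_N+\dt u_N+(1-\Delta)u_N+\nabla U_N(u_N)=\sqrt2\,\xi
\end{equation}
is a finite-dimensional Langevin system together with independent linear modes. It is globally well-posed and preserves $d\rhoo_N=Z_N^{-1}e^{-U_N}d\muu_1$; see \cite[Section 5]{FZ}.

\begin{theorem}\label{THM:3}
Let $u_N$ solve \eqref{UF}--\eqref{eqN} with data of law $\rhoo_N$, and let $\eps>0$.

\smallskip\noindent
\textup{(i)} If $\be^2<8\pi$, the processes $(u_N,\dt u_N)$ are tight in $C(\R_+;\cH^{-\eps})$, and every limit point is a stationary Gibbs solution.

\smallskip\noindent
\textup{(ii)} If $\be^2\ge8\pi$, the difference between $(u_N,\dt u_N)$ and the linear solution with the same data and noise tends to $0$ in probability in $C(\R_+;\cH^{-\eps})$. The same is true for data of law $\muu_1$.
\end{theorem}

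\begin{remark}[What is not proved]
Unlike the results of \cite{ORW,FZ}, Theorem \ref{THM:1} is not a well-posedness statement. When $d_\be<0$ there are no singular points, and causal Gibbs solutions are pathwise unique; see Remark \ref{RMK:uniq}. When $d_\be\ge0$ we do not prove uniqueness, the Markov property, or that $u$ is a function of the data and the noise. We also do not show that the limit points in Theorem \ref{THM:3}\,(i) are causal. The solution in Theorem \ref{THM:1} comes from a different approximation.
\end{remark}

\subsection{Overview of the proofs}

We write
\[
b=\frac{\be}{\sqrt{2\pi}},\qquad Q=\frac2b+\frac b2 .
\]
Then $\be^2<8\pi$ means $b<2$, which gives $Q>2$, and $d_\be=3-\frac{Q^2}2$.

Solutions of \eqref{eq2} are obtained by the compactness method for invariant measures of Albeverio and Cruzeiro \cite{AC}; see \cite{BTT} for dispersive equations. That method only uses the law of $u$ at one time. It does not relate the chaos of $u$ to the chaos of $\Psi$, and so it does not give \eqref{veq}. For this we must control $v$ on the Lebesgue-null sets which carry these measures.

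\medskip\noindent
{\it $\bullet$ The Gibbs measure on spacelike surfaces.}
The remainder $v$ is the convolution of $-\cN$ with a kernel that is singular on the light cone. Information at fixed times cannot prevent the mass of $\cM$ from concentrating along a cone. Estimating the cone singularity one time slice at a time is what leads to the restriction $\be^2<\frac{2\pi}{11}$ in \cite{FZ}. We slice by cones instead.

The reason why this is possible is short. Take an observable of the field at mutually spacelike positions, and differentiate its expectation in one of the times. This produces a component of the velocity, which is a centered Gaussian. By finite speed of propagation, forward and backward in time, the observable does not depend on that component. So the derivative vanishes. This is a multi-point form of the fluctuation-dissipation relation \cite{Kubo}. For a related use of null directions in the invariance problem for $(1+1)$-dimensional wave maps, see \cite{BJ}.

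Frequency truncation destroys finite speed of propagation. We therefore let the interaction act only on small, well separated discs. This approximation has an exact Gibbs measure, and its speed of propagation tends to $1$.

\medskip\noindent
{\it $\bullet$ Counting bad boxes.}
Under $\mu_1$ the chaos has few moments, but under $\rho$ its total mass has an exponential moment. Together with \eqref{causal}, this makes the cone singularity negligible away from the tip. As a result, the part of $v$ at scale $r$ is small outside about $r^{-3+Q^2/2}$ boxes of size $r$. These boxes have volume at most $r^2$, and subcritical chaos gives them little mass, however they are correlated with it. Passing to the limit in the identity $\cM^\pm_\dl=e^{\pm\be v_\dl}\Theta^\pm_\dl$ then gives \eqref{veq}. The same count bounds the dimension of $\cS$, in the spirit of partial regularity for the Navier--Stokes equations \cite{CKN,FR}.

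\medskip\noindent
{\it $\bullet$ Thick points.}
The field $\sqrt{2\pi}\,\Psi$ is log-correlated in three dimensions, so it has points of every thickness $a<\sqrt6$. The Gibbs weight prevents $\sqrt{2\pi}\,u$ from having thickness above $Q$; this is the mechanism behind the Seiberg bound \cite{DKRV}. If $Q<a<\sqrt6$, the remainder must therefore diverge at all $a$-thick points of $\Psi$. This gives the lower bound in Theorem \ref{THM:2}.

\medskip\noindent
{\it $\bullet$ Mixing.}
Our approximate potentials are convex, so \eqref{mix} follows from the dimension-free estimate of Cao, Lu, and Wang \cite{CLW}. Their method was brought to singular wave equations, for the $\Phi^4$ and sine-Gordon interactions, by Barashkov, Di Ges\`u, and Laarne \cite{BDL}.

\medskip

Section \ref{SEC:2} states the results we use from the literature. Sections \ref{SEC:3} and \ref{SEC: 4} contain the kernel estimates and the estimates on the stochastic objects. We construct the solutions in Section \ref{SEC:5}, and we analyze the remainder and prove Theorems \ref{THM:1} and \ref{THM:2} in Section \ref{SEC:6}.

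\section{Preliminaries}\label{SEC:2}

\subsection{Notations}
Implicit constants may depend on $\be$, $\iota_\pm$, the length of the time interval, and the exponents under consideration. Measures on $\R_+\times\T^2$ are extended by zero to negative times and periodically to $x\in\R^2$, and space-time convolutions are taken on $\R\times\R^2$.

The retarded fundamental solution of $\dt^2+\dt+1-\Delta$ on $\R\times\R^2$ is
\begin{equation}\label{kernel}
\cD(t,x)=e^{-\frac t2}\cos\Big(\tfrac{\sqrt3}2\sqrt{t^2-|x|^2}\Big)W(t,x),\qquad
W(t,x)=\frac{\ind_{\{|x|<t\}}}{2\pi\sqrt{t^2-|x|^2}} .
\end{equation}
Thus $|\cD|\le W$, and \eqref{eq2} is equivalent to $v=-\cD*\cN$.

\subsection{Gaussian multiplicative chaos}
Let $X$ be a centered Gaussian field, on $\T^2$ (then $d=2$) or on a cube in $\R^3$ (then $d=3$), with covariance $-\log|z-z'|+O(1)$. By an \emph{approximation} of $X$ we mean a sequence of centered Gaussian fields $X_n$, each a linear function of $X$, such that
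\begin{itemize}
\item $X_n$ has covariance $-\log(|z-z'|+\dl_n)+O(1)$, where $\dl_n\to0$;
\item the covariances converge in measure to that of $X$;
\item $\E[\zeta X_n]\to\E[\zeta X]$ in measure for each $\zeta$ in the Gaussian space of $X$.
\end{itemize}
The fields $\sqrt{2\pi}f_\dl$ and $\sqrt{2\pi}\,\Pi_Nf$ are approximations of $\sqrt{2\pi}f$ under $\mu_1$.

\begin{lemma}\label{LEM:gmc}
Let $a>0$ and $\mathcal G_n=\exp(aX_n-\frac{a^2}2\E[X_n^2])\,dz$.

\noindent
\textup{(i)} If $a^2<2d$, there is a random measure $\mathcal G$, independent of the approximation, such that $\int g\,d\mathcal G_n\to\int g\,d\mathcal G$ in $L^1$ for every bounded continuous $g$. Almost surely $\mathcal G$ charges every open set. Shifting $X$ by a Cameron--Martin function $h$ multiplies $\mathcal G$ by $e^{ah}$.

\noindent
\textup{(ii)} If $a^2<2d$ and $-\infty<p<2d/a^2$, then for balls $B_r$ of radius $r\les1$,
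\[
\E[\mathcal G(B_r)^p]\les r^{\,dp-\frac{a^2}2p(p-1)} .
\]
For $p\ge1$ the same bound holds for $\mathcal G_n$, uniformly over $\dl_n\le r$.

\noindent
\textup{(iii)} If $a^2\ge2d$, the total mass of $\mathcal G_n$ tends to $0$ in probability.
\end{lemma}

The moment bounds and (iii) are classical for scale-invariant fields. They transfer to the present setting by Kahane's convexity inequality, which is insensitive to bounded changes of the covariance; see \cite{Kahane} and \cite[Section 2]{RV}. The moment bounds give uniform integrability, and the convergence in (i) is then Shamov's approximation theorem \cite{Shamov}.

Since $\rho$ has a bounded density, (ii) gives
\begin{equation}\label{moments}
\E_\rho[M^\pm(B_r)^p]\les r^{\zeta(p)},\qquad \zeta(p)=bQp-\tfrac{b^2}2p^2,\qquad p<\tfrac4{b^2}.
\end{equation}
Note that $\zeta(p)>2$ for $1<p<4/b^2$. The point $p=Q/b$ lies in this interval, and $\zeta(Q/b)=Q^2/2$.

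\subsection{Hypocoercivity}
We use the following special case of \cite[Theorem 1]{CLW}.

\begin{lemma}\label{LEM:clw}
There are absolute constants $C,c>0$ with the following property. Let $H\in C^2(\R^n)$ have a bounded Hessian with $D^2H\ge\mathrm{Id}$. Let $P_t$ be the semigroup of
\[
dq=p\,dt,\qquad dp=-(p+\nabla H(q))\,dt+\sqrt2\,dB ,
\]
and let $\pi\propto e^{-H(q)-|p|^2/2}dq\,dp$. Then $\|P_tF\|_{L^2(\pi)}\le Ce^{-ct}\|F\|_{L^2(\pi)}$ whenever $\int F\,d\pi=0$.
\end{lemma}

\section{Kernel estimates}\label{SEC:3}

Take a continuous partition of unity $1=\sum_{j\ge0}\psi_j$ on $(0,\infty)$, with $\psi_0$ supported in $[\frac12,\infty)$ and $\psi_j$ supported in $[2^{-j-1},2^{-j+1}]$ for $j\ge1$. Set
\[
W_j=\psi_j(t-|x|)W,\qquad \cD_j=\psi_j(t-|x|)\cD .
\]
These kernels are bounded and continuous. For $r,A>0$ define
\[
K_{r,A}(t,x)=r^{-\frac12}(|x|+r)^{-\frac12}\,\ind_{\{|t-|x||<Ar\}} .
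\]

\begin{lemma}\label{LEM:ker}
Let $1\le j\le m$, $r=2^{-j}$ and $\dl=2^{-m}$. Then
\[
W_j+\eta_\dl*W_j\les K_{r,4}\qquad\text{and}\qquad \eta_\dl*\sum_{k>m}W_k\les K_{\dl,4}.
\]
Moreover, $K_{r,4}(t+t',x+x')\les K_{r,10}(t,x)$ whenever $|t'|+|x'|\le5r$.
\end{lemma}

\begin{proof}
On the support of $W_j$ we have $t-|x|\sim r$ and $t+|x|\sim|x|+r$. A displacement of size $O(r)$ changes $t-|x|$ by $O(r)$ and changes $|x|+r$ by a bounded factor. This proves the first and last assertions.

The function $\eta_\dl*\sum_{k>m}W_k$ is supported in $\{|t-|x||\le2\dl\}$. If $|x|\le10\dl$, it is at most $C\dl^{-2}\int W(t,y)\,dy\les\dl^{-1}$. If $|x|>10\dl$, polar coordinates bound it by
\[
C\dl^{-2}\cdot\dl\cdot|x|^{-\frac12}\int_0^\dl\tau^{-\frac12}d\tau\les\dl^{-\frac12}|x|^{-\frac12}.\qedhere
\]
\end{proof}

\section{Stochastic objects}\label{SEC: 4}

In this section $\be^2<8\pi$.

\subsection{The Gibbs measure}
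The definition of $\rho$ immediately gives
\begin{equation}\label{expmom}
\E_\rho\big[e^{U/2}\big]\le Z^{-1}<\infty .
\end{equation}

\begin{lemma}\label{LEM:static}
\textup{(i)} For some $s>0$ we have $\E_\rho\|\iota_+M^+-\iota_-M^-\|_{H^{s-1}}^2<\infty$.

\noindent
\textup{(ii)} For every $\lambda>Q$ we have $\E_\rho\exp(\lambda\sqrt{2\pi}f_\dl(x))\les\dl^{-\lambda Q}$, uniformly in $x$ and $\dl\le1$.
\end{lemma}

\begin{proof}
(i) Fix $1<p<\min(2,4/b^2)$. By \eqref{moments} and \eqref{expmom}, for small $\kappa>0$,
\[
\E_\rho[M(B_r)^2]\le r^{-\kappa}\,\E_\rho[M(B_r)^p]+\E_\rho\big[U^2\ind_{\{U>r^{-\kappa}\}}\big]\les r^{2+\kappa}.
\]
The kernel of $(1-\Delta)^{s-1}$ is $O(|x|^{-2s})$. So the expectation in (i) is at most a constant times $\sum_rr^{-2s-2}r^{2+\kappa}$, the sum being over dyadic $r\le1$. This is finite if $2s<\kappa$.

(ii) The variable $\sqrt{2\pi}f_\dl(x)$ has variance $\log\frac1\dl+O(1)$ under $\mu_1$. Tilting by $\exp(\lambda\sqrt{2\pi}f_\dl(x))$ shifts $\sqrt{2\pi}f$ by a Cameron--Martin function which is at least $\lambda\log\frac1\dl-C$ on $B=B(x,\dl)$. Hence, for any $q>0$, Lemma \ref{LEM:gmc} gives
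\[
\E_\rho e^{\lambda\sqrt{2\pi}f_\dl(x)}
\les\dl^{-\frac{\lambda^2}2}\,\E_{\mu_1}\exp\big(-c\,\dl^{-b\lambda}M^+(B)\big)
\les\dl^{-\frac{\lambda^2}2+b\lambda q+\zeta(-q)} .
\]
With $bq=\lambda-Q$, the exponent equals $-\lambda Q+Q^2/2\ge-\lambda Q$.
\end{proof}

\begin{lemma}\label{LEM:nothick}
Let $u$ be a Gibbs solution and let $T>0$. Almost surely,
\[
\limsup_{\dl\to0}\ \sup_{[0,T]\times\T^2}\frac{\sqrt{2\pi}\,u_\dl}{\log(1/\dl)}\le Q .
\]
\end{lemma}

\begin{proof}
Since $(u,\dt u)$ has law $\rhoo$ at each time, $\|\nabla_{t,x}u_\dl(z)\|_{L^8(\Omega)}\les\dl^{-1}$ uniformly in $z$. Apply the embedding $W^{1,4}\subset L^\infty$, in three dimensions, to $\exp(\lambda\sqrt{2\pi}u_\dl/8)$. By the Cauchy--Schwarz inequality and Lemma \ref{LEM:static}\,(ii),
\[
\E\sup_{[0,T]\times\T^2}e^{\frac\lambda2\sqrt{2\pi}u_\dl}\les\dl^{-\frac{\lambda Q}2-4}.
\]
The Borel--Cantelli lemma bounds the $\limsup$ by $Q+10/\lambda$, and $\lambda>Q$ is arbitrary.
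\end{proof}

\subsection{Thick points of the stochastic convolution}
The law of $\Psi$ has a bounded density with respect to the law of the stationary Gaussian solution of the linear equation. It is therefore enough to prove the next lemma in the Gaussian case.

\begin{lemma}\label{LEM:thick}
Let $0<a<\sqrt6$. Almost surely, for every non-empty open set $O$, the set
\[
\mathcal T_a=\Big\{z:\ \lim_{\dl\to0}\frac{\sqrt{2\pi}\,\Psi_\dl(z)}{\log(1/\dl)}=a\Big\}
\]
satisfies $\dim(\mathcal T_a\cap O)\ge3-\frac{a^2}2$.
\end{lemma}

\begin{proof}
We may take $O$ to be a fixed small cube. Let $G(x)=-\frac1{2\pi}\log|x|+O(1)$ be the Green function of $1-\Delta$ on $\T^2$. Computing on each Fourier mode, for small $|t|$ and $|x|$ the stationary field has covariance
\[
G(x)-\int_0^{|t|}\cD(\tau,x)\,d\tau=-\tfrac1{2\pi}\log(|t|+|x|)+O(1),
\]
where we used \eqref{kernel}; see also \cite[Proposition 5.5]{Zine}. So Lemma \ref{LEM:gmc} applies with $d=3$ to $X=\sqrt{2\pi}\,\Psi$ and its approximations $X_\dl$. Let $\mathcal G$ be the resulting chaos with parameter $a$. It is almost surely non-zero.

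Consider the finite measure $\mathcal G(dz)\,d\PP$. By Girsanov's theorem and the $L^1$ convergence in Lemma \ref{LEM:gmc}\,(i), conditionally on $z$ the variable $X_\dl(z)$ is Gaussian, with mean $a\log\frac1\dl+O(1)$ and variance $\log\frac1\dl+O(1)$. By the Borel--Cantelli lemma, $\mathcal G$ is almost surely carried by $\mathcal T_a$.

Now let $1<p<6/a^2$ and $\alpha<3-a^2p/2$. Summing over the dyadic cubes $R$ of side $r$,
\[
\E\sum_R\mathcal G(R)\ind_{\{\mathcal G(R)>r^\alpha\}}\le r^{-\alpha(p-1)}\sum_R\E[\mathcal G(R)^p]\les r^{(p-1)(3-a^2p/2-\alpha)} .
\]
This is summable over dyadic $r$. Hence, for $\mathcal G$-almost every $z$, all small dyadic cubes containing $z$ satisfy $\mathcal G(R)\le r^\alpha$. The mass distribution principle gives $\dim(\mathcal T_a\cap O)\ge\alpha$. Let $p\downarrow1$.
\end{proof}

\section{Construction of the dynamics}\label{SEC:5}

\subsection{Compactness and the proof of Theorem \ref{THM:3}}

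\begin{proposition}\label{PROP:compact}
Let $\be^2<8\pi$. Suppose that the potentials $U_N\ge0$ satisfy $\|\nabla U_N\|_{L^1(\T^2)}\les U_N$ and $\nabla U_N=\be(\iota_+M_N^+-\iota_-M_N^-)$, where
\begin{equation}\label{L1conv}
U_N\to U,\qquad \int g\,M_N^\pm\,dx\to\int g\,dM^\pm\qquad\text{in }L^1(\mu_1)
\end{equation}
for every continuous $g$. Let $u_N$ be stationary solutions of \eqref{eqN} with marginals $\rhoo_N$. Then $(u_N,\dt u_N)$ is tight in $C(\R_+;\cH^{-\eps})$ for each $\eps>0$, and every limit point is a stationary Gibbs solution.

More precisely, after passing to a subsequence and changing the probability space, $(u_N,\dt u_N)\to(u,\dt u)$ almost surely, and
\begin{equation}\label{Mconv}
\int g\,M_N^\pm[u_N(t)]\,dx\,dt\longrightarrow\int g\,d\cM^\pm
\end{equation}
in probability for every $g\in C_c(\R_+\times\T^2)$.
\end{proposition}

\begin{proof}
By \eqref{L1conv}, $Z_N\to Z>0$. So $\rhoo_N\le C\muu_1$, $\rhoo_N\to\rhoo$ in total variation, and $\sup_N\E_{\rhoo_N}e^{U_N/2}<\infty$.

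Let $\Psi_N$ be the linear solution with the data and noise of $u_N$. Its law is dominated by $C$ times a fixed Gaussian law, so it is tight. Since $L^1\subset H^{-1-\eps}$, stationarity bounds $\nabla U_N(u_N)$ in $L^2(\Omega;L^2([0,T];H^{-1-\eps}))$. By the energy estimate and the equation, $u_N-\Psi_N$ and its time derivative form a pair which is bounded in
\[
L^2\big(\Omega;\,C([0,T];\cH^{-\eps})\cap H^1([0,T];\cH^{-1-\eps})\big)
\]
for every $\eps>0$. Tightness follows from the Arzel\`a--Ascoli theorem.

By Skorokhod's theorem we may assume that a subsequence converges almost surely, jointly with the driving Wiener processes. The limit is stationary with marginal $\rhoo$. The increments of the limiting Wiener process are independent of the joint past, because this holds for each $N$.

To prove \eqref{Mconv}, replace $M_N^\pm[u_N(t)]$ by $M_\dl^\pm[u_N(t)]$, and $M^\pm[u(t)]$ by $M^\pm_\dl[u(t)]$. All time marginals are dominated by $C\mu_1$. So, by \eqref{L1conv} and Lemma \ref{LEM:gmc}\,(i), the errors tend to $0$ in $L^1(\Omega)$ when first $N\to\infty$ and then $\dl\to0$. For fixed $\dl$, the map $f\mapsto M^\pm_\dl[f]$ is continuous on $H^{-\eps}$. This proves \eqref{Mconv}. We can now pass to the limit in the weak form of \eqref{eqN}, which gives \eqref{eq2}.
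\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:3}]
For \eqref{UF} we have $M_N^\pm=\gamma_N\Pi_Ne^{\pm\be\Pi_Nf}$. The operators $\Pi_N$ are uniformly bounded on $L^1$, and $\Pi_Ng\to g$ uniformly for continuous $g$. So (i) follows from Lemma \ref{LEM:gmc}\,(i) and Proposition \ref{PROP:compact}.

If $\be^2\ge8\pi$, then $U_N\to0$ in $\mu_1$-probability by Lemma \ref{LEM:gmc}\,(iii). Bounded convergence gives $Z_N\to1$, $\|\rhoo_N-\muu_1\|_{\mathrm{TV}}\to0$, and
\[
\E_{\rhoo_N}\|\nabla U_N\|_{L^1}\les Z_N^{-1}\,\E_{\mu_1}\big[U_Ne^{-U_N}\big]\longrightarrow0 .
\]
By stationarity, the nonlinear term tends to $0$ in $L^1(\Omega;L^1([0,T];H^{-1-\eps}))$. The energy estimate gives (ii) for data of law $\rhoo_N$. The convergence in total variation transfers it to $\muu_1$.
\end{proof}

\subsection{An approximation with finite speed of propagation}
From now on $\be^2<8\pi$. For each $N\in\N$ let $L_N=N+4$. We use two further parameters, a small mesh $\ell_N$ with $2\pi/\ell_N\in\N$ and a large height $T_N$, which are chosen below.

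Let $\{x_i\}$ be the square grid of mesh $\ell_N$ in $\T^2$. Let $B_i$ be the closed disc of radius $\ell_N/L_N$ centered at $x_i$, and put
\[
\eta_i=\eta_{\ell_N/L_N}(\cdot-x_i),\qquad q_i(f)=\jb{f,\eta_i},\qquad c_N=e^{-\frac{\be^2}2\E_{\mu_1}[q_i^2]} .
\]
Let $e_N(y)=e^y$ for $y\le T_N$, and continue $e_N$ beyond $T_N$ by its second-order Taylor polynomial. Then $e_N$ is $C^2$ and convex, $e_N''$ is bounded, and $0<e_N'\le e_N\le e^y$. We now redefine
\begin{equation}\label{UL}
U_N(f)=\ell_N^2c_N\sum_i\sum_\pm\iota_\pm e_N(\pm\be q_i(f)),\qquad
M_N^\pm=\ell_N^2c_N\sum_ie_N'(\pm\be q_i(f))\,\eta_i .
\end{equation}

\begin{lemma}\label{LEM:approx}
The parameters can be chosen so that $\ell_N\to0$ and \eqref{L1conv} holds. For the potential \eqref{UL}, equation \eqref{eqN} is globally well-posed and preserves $\rhoo_N$. Its stationary solution, defined for $t\in\R$, satisfies \eqref{mix}, and $u_N(-t)$ has the same law as $u_N(t)$ as a process.
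\end{lemma}

\begin{proof}
Fix the value $L$ of $L_N$, and let the mesh $\ell$ tend to $0$. Consider the field equal to $\sqrt{2\pi}\,q_i(f)$ on the grid cell centered at $x_i$. Its covariance is $-\log(|x-y|+\ell)+O_L(1)$, and it converges off the diagonal to that of $\sqrt{2\pi}f$. For $h\in H^1$, the corresponding step functions converge to $h$ in $L^2$, by the Poincar\'e inequality on each cell. So this field is an approximation in the sense of Lemma \ref{LEM:gmc}, and the sums in \eqref{UL}, with $e_N$ replaced by the exponential, converge in $L^1(\mu_1)$ against continuous functions.

Take a dense sequence of continuous functions beginning with the constant $1$. Choose $\ell_N\le1/N$ so small, and then $T_N$ so large, that the $L^1(\mu_1)$ errors are at most $1/N$ for $U_N$ and for the first $N$ test functions. The expected total masses are bounded, so \eqref{L1conv} follows.

The force $\nabla U_N$ is a globally Lipschitz map from $H^{-\eps}$ into a finite-dimensional space of smooth functions. This gives global well-posedness. Next, replace each $\eta_i$ by its Fourier projection onto $\{|n|\le K\}$. The equation becomes a finite-dimensional Langevin system with a convex potential, together with independent linear modes. It preserves its Gibbs measure and is reversible up to the sign of the velocity. Lemma \ref{LEM:clw} applies on the span of any finite set of modes containing $\{|n|\le K\}$. With the Markov property, it gives \eqref{mix}.

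As $K\to\infty$, the Gibbs measures converge in total variation, and the solutions converge by Gr\"onwall's inequality. The three properties pass to the limit. For \eqref{mix}, one first takes $F$ and $G$ bounded and continuous, and then uses density.
\end{proof}

Let $d_N$ be the pseudo-distance on $\T^2$ obtained by minimizing, over all paths, the length travelled outside $\bigcup_iB_i$. For $i\ne k$ we have $\dist(B_i,B_k)\ge(1-2/L_N)|x_i-x_k|$. The triangle inequality then gives
\begin{equation}\label{dN}
d_N(B_i,B_k)\ge\big(1-\tfrac2{L_N}\big)|x_i-x_k|,\qquad
d_N(x,y)\ge\big(1-\tfrac2{L_N}\big)|x-y|-\tfrac{2\ell_N}{L_N}.
\end{equation}

\begin{lemma}\label{LEM:speed}
Consider two solutions of \eqref{eqN}, with the potential \eqref{UL} and the same noise. Suppose that their data differ by a smooth pair supported in a compact set $A$. Then at time $t\ge0$ they agree on $\{x:d_N(A,x)>t\}$.
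\end{lemma}

\begin{proof}
Let $w$ be the difference and let $\tau_i=d_N(A,B_i)$. By Duhamel's formula, $w$ is the sum of a linear wave issued from $A$ and of waves produced by sources $F_k(t')\eta_k$, where $|F_k(t')|\les_N|q_k(w(t'))|$. Linear waves have speed one.

Suppose that $t\le\tau_i$. Then the first wave does not contribute to $q_i(w(t))$. The source at $(k,t')$ contributes only if $t'\le t-\dist(B_i,B_k)\le\tau_k$. Hence $y(t)=\sum_i\ind_{\{t\le\tau_i\}}|q_i(w(t))|$ satisfies $y(t)\les_N\int_0^ty$, and so $y=0$.

It follows that $F_k$ vanishes before time $\tau_k$. Therefore, at time $t$, every wave in the sum is supported in $\{d_N(A,\cdot)\le t\}$.
\end{proof}

\subsection{Invariance on spacelike surfaces}

\begin{proposition}\label{PROP:spacelike}
Let $u_N$ be the stationary solution from Lemma \ref{LEM:approx}. Let $A_1,\dots,A_m\subset\T^2$ be compact, and suppose that
\begin{equation}\label{sep}
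|t_j-t_k|<d_N(A_j,A_k)\qquad\text{for all }j\ne k .
\end{equation}
Let $\{g_{j,l}\}$ be a finite family of smooth functions, with $g_{j,l}$ supported in $A_j$. Then $(\jb{u_N(t_j),g_{j,l}})_{j,l}$ has the same law as $(\jb{u_N(0),g_{j,l}})_{j,l}$.
\end{proposition}

\begin{proof}
The set of $(t_1,\dots,t_m)$ satisfying \eqref{sep} is open and convex, and it contains the origin. Let $F\in C_b^1$ be evaluated at the variables $\jb{u_N(t_j),g_{j,l}}$. It suffices to show that
\begin{equation}\label{deriv}
\partial_{t_j}\E[F]=\sum_l\E\big[\partial_{j,l}F\cdot\jb{\dt u_N(t_j),g_{j,l}}\big]
\end{equation}
vanishes on this set.

Condition on $(u_N,\dt u_N)(t_j)=(f_0,f_1)$. By the Markov property and reversibility, the future and the past are then the solutions with data $(f_0,f_1)$ and $(f_0,-f_1)$, driven by independent noises. This defines a version $\Xi(f_0,f_1)$ of the conditional expectation of $\partial_{j,l}F$.

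Replace $f_1$ by $f_1+\lambda g_{j,l}$, keeping both noises fixed. The variables with index $j$ are functions of $f_0$, so they do not change. The variables with index $k\ne j$ do not change either, by Lemma \ref{LEM:speed} and \eqref{sep}. Thus
\[
\Xi(f_0,f_1+\lambda g_{j,l})=\Xi(f_0,f_1)\qquad\text{for all }\lambda\in\R .
\]
Under $\rhoo_N$, the velocity $f_1$ is a white noise independent of $f_0$. So $\jb{f_1,g_{j,l}}$ is centered and independent of $\Xi(f_0,f_1)$, and each term in \eqref{deriv} is zero.
\end{proof}

\begin{proposition}\label{PROP:exist}
Any limit point of the stationary solutions from Lemma \ref{LEM:approx} is a stationary causal Gibbs solution, and satisfies \textup{(ii)} and \textup{(iii)} of Theorem \ref{THM:1}.
\end{proposition}

\begin{proof}
Proposition \ref{PROP:compact} shows that limit points exist and are stationary Gibbs solutions. The bound \eqref{mix} passes to the limit as in Lemma \ref{LEM:approx}. Property (ii) follows from Proposition \ref{PROP:spacelike} with $A_j=\overline{O_j}$, since \eqref{dN} implies \eqref{sep} for large $N$.

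It remains to prove \eqref{causal}. The measure $\cM$ lives on $\{t>0\}$, and replacing $\phi$ by $\max(\phi,0)$ only enlarges the slab there. So we may assume that $\phi\ge0$. By monotone convergence we may assume that $\Phi$ is Lipschitz. By Fatou's lemma we may replace $\phi$ by $\theta\phi$ with $\theta<1$, and let $\theta\uparrow1$ at the end.

Put $m_i(f)=\ell_N^2c_N\sum_\pm\iota_\pm e_N'(\pm\be q_i(f))$ and
\[
\widetilde\cM_N=dt\sum_im_i(u_N(t))\,\dl_{x_i}.
\]
By \eqref{Mconv}, and since the discs $B_i$ shrink to points, $\widetilde\cM_N\to\cM$ vaguely, almost surely along a subsequence.

For large $N$ we have $1-2/L_N>\theta$. By \eqref{dN}, the discs $B_i$ and the times $\theta\phi(x_i)+\tau$ then satisfy \eqref{sep} for every $\tau$. Jensen's inequality and Proposition \ref{PROP:spacelike} give
\begin{align*}
\E\,\Phi\Big(\frac1h\int\ind_{\{\theta\phi<t<\theta\phi+h\}}\,g\,d\widetilde\cM_N\Big)
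&\le\frac1h\int_0^h\E\,\Phi\Big(\sum_ig(x_i)\,m_i\big(u_N(\theta\phi(x_i)+\tau)\big)\Big)d\tau\\
&=\E_{\rhoo_N}\Phi\Big(\sum_ig(x_i)\,m_i\Big).
\end{align*}
By \eqref{L1conv}, the right-hand side tends to $\E_\rho\Phi(\int g\,dM)$. The slab is open, so the integral on the left is lower semicontinuous under vague convergence. Fatou's lemma concludes the proof.
\end{proof}

\section{The remainder equation}\label{SEC:6}

Throughout this section $\be^2<8\pi$, and $u$ is an arbitrary causal Gibbs solution. We fix $T\in\N$ and work on $\Lambda=[0,T]\times\T^2$.

\subsection{Bad boxes}
Fix a small $\eps>0$. For $r=2^{-j}$, divide $\Lambda$ into boxes $R$ of size $r\times2\pi r\times2\pi r$, with centers $z_R$. We call $R$ \emph{bad} if
\[
K_{r,10}*\cM(z_R)>r^\eps ,
\]
and we let $\cB_j$ be the union of the bad boxes of generation $j$.

\begin{lemma}\label{LEM:bad}
We have $\PP(R\text{ is bad})\les r^{\frac{Q^2}2-C_0\eps}$, where $C_0=2Q^2+Q/b$.
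\end{lemma}

\begin{proof}
Write $z_R=(t_0,x_0)$ and $\varrho=r^{1-4\eps}$. Split the convolution as $Y_1+Y_2$, where $Y_1$ is the contribution of $|x-x_0|\le\varrho$. In both parts the kernel is supported in the slab
\[
\big|t-(t_0-|x-x_0|)\big|<10r .
\]

In $Y_1$ the kernel is at most $r^{-1}$. Apply \eqref{causal} with $\phi(x)=t_0-|x-x_0|_{\T^2}-10r$, with $h=20r$, and with a bump function $g$ supported in $B(x_0,2\varrho)$. For $p=Q/b$, \eqref{moments} gives
\[
\E[Y_1^p]\les\E_\rho[M(B(x_0,2\varrho))^p]\les\varrho^{\frac{Q^2}2}.
\]
Hence $\PP(Y_1>r^\eps/2)\les r^{Q^2/2-C_0\eps}$.

In $Y_2$ the kernel is at most $(r\varrho)^{-1/2}=r^{2\eps-1}$, and only $|x-x_0|\le T+10$ contributes. Cover this part of $\R^2$ by finitely many unit squares. Each square embeds isometrically in $\T^2$, so the restriction of $|x-x_0|$ to it extends to a $1$-Lipschitz function on $\T^2$. Apply \eqref{causal} with $g=1$ to each of these functions. By \eqref{expmom},
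\[
\E[Y_2^p]\les r^{2\eps p}\,\E_\rho[U^p]\les r^{2\eps p}\qquad\text{for every }p\ge1 .
\]
So $\PP(Y_2>r^\eps/2)$ is smaller than any power of $r$.
\end{proof}

Since $Q>2$, we can assume from now on that $\frac{Q^2}2-C_0\eps\ge2$. Let
\[
\cM_\dl^\pm=dt\,M_\dl^\pm[u(t)],\qquad \Theta_\dl^\pm=dt\,M_\dl^\pm[\Psi(t)].
\]

\begin{lemma}\label{LEM:mass}
There is $c>0$ such that $\E[\nu(\cB_j)]\les2^{-cj}$ whenever $\nu$ is one of $\cM^\pm$, $\Theta^\pm$, $\cM_\dl^\pm$, $\Theta^\pm_\dl$, with $\dl\le2^{-j}$.
\end{lemma}

\begin{proof}
Fix $1<p<4/b^2$. The laws of $u(t)$ and $\Psi(t)$ are dominated by $C\mu_1$. So Minkowski's inequality in time and Lemma \ref{LEM:gmc}\,(ii) give
\[
\|\nu(R)\|_{L^p(\Omega)}\les r^{3-\frac{b^2}2(p-1)} .
\]
There are $O(r^{-3})$ boxes. By H\"older's inequality and Lemma \ref{LEM:bad},
\[
\E[\nu(\cB_j)]\le\sum_R\|\nu(R)\|_{L^p(\Omega)}\,\PP(R\text{ is bad})^{1-\frac1p}\les r^{(p-1)(\frac2p-\frac{b^2}2)} .
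\]
The exponent is positive because $p<4/b^2$.
\end{proof}

Define the continuous functions $v^J=-\sum_{j\le J}\cD_j*\cN$. We have $|\cN|\le\be\cM$, and $v_\dl=-(\eta_\dl*\cD)*\cN$ at every point. Hence Lemma \ref{LEM:ker} gives, for $j\ge1$ and $\dl=2^{-m}$ with $m>J$,
\begin{alignat}{2}
|\cD_j*\cN|\le\be\,W_j*\cM&\les2^{-\eps j}&\qquad&\text{on }\Lambda\setminus\cB_j,\label{good1}\\
|v_\dl-\eta_\dl*v^J|&\le C2^{-\eps J}&&\text{on }\Lambda\setminus\bigcup_{J<j\le m}\cB_j .\label{good2}
\end{alignat}
If $z$ lies in only finitely many $\cB_j$, these bounds show that $v^J(z)$ and $v_\dl(z)$ converge to the same finite limit. Thus
\begin{equation}\label{Sbound}
\cS\cap\Lambda\subset\cB_\infty:=\limsup_{j\to\infty}\cB_j,\qquad\text{and}\qquad v^J\to v\ \text{ on }\Lambda\setminus\cB_\infty .
\end{equation}

\subsection{Identification of the nonlinearity}

\begin{proposition}\label{PROP:ident}
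Almost surely, $\cS$ is null for $\cM^\pm$ and $\Theta^\pm$, and $\cM^\pm=e^{\pm\be v}\Theta^\pm$.
\end{proposition}

\begin{proof}
By Lemma \ref{LEM:mass} and the Borel--Cantelli lemma, $\cB_\infty$ is almost surely null for these four measures. With \eqref{Sbound}, this proves the first claim.

We prove the second claim for the sign $+$; the other sign is identical. By Lemma \ref{LEM:gmc}\,(i), $\cM_\dl^+\to\cM^+$ and $\Theta_\dl^+\to\Theta^+$ weakly on $\Lambda$, almost surely along a deterministic subsequence of $\dl=2^{-m}$. Along this subsequence, set
\[
\kappa_J=\liminf_{m\to\infty}\,(\cM_\dl^++\Theta^+_\dl)\Big(\bigcup_{J<j\le m}\cB_j\Big).
\]
Fatou's lemma and Lemma \ref{LEM:mass} give $\E[\kappa_J]\les2^{-cJ}$. In particular $\sum_J\kappa_J<\infty$ almost surely.

For each $\dl$ we have the exact identity $\cM_\dl^+=e^{\be v_\dl}\Theta_\dl^+$. Let $g$ be continuous with $0\le g\le1$, and put $a_J=\exp(C\be2^{-\eps J})$. By \eqref{good2},
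\[
\int_\Lambda g\,d\cM_\dl^+\le a_J\int_\Lambda g\,e^{\be\eta_\dl*v^J}d\Theta_\dl^++\cM^+_\dl\Big(\bigcup_{J<j\le m}\cB_j\Big).
\]
Since $v^J$ is continuous, we may let $m\to\infty$, and we obtain
\[
\int_\Lambda g\,d\cM^+\le a_J\int_\Lambda g\,e^{\be v^J}d\Theta^++\kappa_J .
\]
Let $\omega_1$ and $\omega_2$ be the densities of $\cM^+$ and $\Theta^+$ with respect to $\nu=\cM^++\Theta^+$. Taking the supremum over $g$ gives
\[
\int_\Lambda\big(\omega_1-a_Je^{\be v^J}\omega_2\big)_+d\nu\le\kappa_J .
\]
The right-hand side is summable in $J$, so the integrand tends to $0$ $\nu$-almost everywhere. Also $a_J\to1$, and $v^J\to v$ $\nu$-almost everywhere by \eqref{Sbound}. Hence $\omega_1\le e^{\be v}\omega_2$.

The same argument applied to $\Theta_\dl^+=e^{-\be v_\dl}\cM_\dl^+$ gives $\omega_2\le e^{-\be v}\omega_1$. So $\omega_1=e^{\be v}\omega_2$. Since $T$ is arbitrary, the proof is complete.
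\end{proof}

\subsection{Proofs of Theorems \ref{THM:1} and \ref{THM:2}}

\begin{proof}[Proof of Theorem \ref{THM:1}]
Take the solution given by Proposition \ref{PROP:exist}. It is stationary and causal, and it satisfies (ii) and (iii). By Lemma \ref{LEM:static}\,(i), $\cN\in L^2_{\mathrm{loc}}(\R_+;H^{s-1})$ almost surely. The energy estimate then gives $(v,\dt v)\in C(\R_+;\cH^s)$. Proposition \ref{PROP:ident} gives the rest of (i), and it turns \eqref{eq2} into \eqref{veq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}]
By Lemma \ref{LEM:bad}, the expected number of bad boxes of generation $j$ is $O(2^{j(d_\be+C_0\eps)})$. For $\alpha>d_\be+C_0\eps$ it follows that, almost surely,
\[
\sum_j\ \sum_{R\text{ bad of generation }j}(\operatorname{diam}R)^\alpha<\infty .
\]
Hence $\dim\cB_\infty\le d_\be+C_0\eps$. The same bound holds for the set of times $t$ such that $\{t\}\times\T^2$ meets infinitely many bad boxes. At any other time, \eqref{good1} and \eqref{good2} show that $v_\dl(t,\cdot)$ converges uniformly. Using \eqref{Sbound} and letting $\eps\downarrow0$ along a sequence, we obtain (ii) and the bound $\dim\cS\le d_\be$.

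For the lower bound, $d_\be>0$ means that $Q<\sqrt6$. Let $Q<a<\sqrt6$. By Lemma \ref{LEM:nothick}, at every $z\in\mathcal T_a$ we have
\[
\limsup_{\dl\to0}\frac{\sqrt{2\pi}\,v_\dl(z)}{\log(1/\dl)}\le Q-a<0 .
\]
So $\mathcal T_a\subset\cS$. Since $v$ is continuous in time with values in distributions, it also follows that $v$ is not essentially bounded in any neighborhood of $z$. By Lemma \ref{LEM:thick}, $\dim(\cS\cap O)\ge3-a^2/2$ for every non-empty open $O$. Letting $a\downarrow Q$ along a sequence completes the proof.
\end{proof}

\begin{remark}\label{RMK:uniq}
Suppose that $d_\be<0$. For small $\eps$, Lemma \ref{LEM:bad} shows that there are almost surely only finitely many bad boxes. By \eqref{good1}, the series $\sum_jW_j*\cM$ converges uniformly on $\Lambda$. So $v$ is continuous, and $\sup_\Lambda W*(\ind_I\cM)\to0$ as the length of the time interval $I$ tends to $0$. If two causal Gibbs solutions have the same data and noise, Proposition \ref{PROP:ident} gives
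\[
|v_1-v_2|\le\be^2\,W*\big(|v_1-v_2|\,(\cM_1+\cM_2)\big).
\]
Arguing on successive short intervals, we find $v_1=v_2$.

This argument fails for $d_\be>0$, because $W*\cM$ is then unbounded on every open set. Uniqueness in that range remains open.
\end{remark}

\end{document}
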